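\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Einstein Cusps and the Connectedness of Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{intro}

A Poincar\'e metric for a conformal manifold of dimension $n\geq 3$ is a conformally compact metric $g_+$ in one higher dimension which has the given conformal infinity and satisfies $\Ric g_+=-ng_+$. The formal problem is well understood (\cite{FG}, \cite{GH}). The only obstruction to a smooth power series solution is the ambient obstruction tensor, which vanishes for conformally Einstein metrics. The formal theory does not say which conformal manifolds lie at infinity of a complete solution, nor how the conformal structure restricts the interior.

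The basic global restriction is the theorem of Witten and Yau \cite{WY}. If one boundary component has positive Yamabe constant, then the boundary is connected and its fundamental group surjects onto that of the interior. Cai and Galloway \cite{CG} extended this to Yamabe constant zero. The case of equality in their argument is the cusp
\begin{equation}\label{cusp}
g_c=dt^2+e^{-2t}g\qquad\text{on } N\times\R,\qquad \Ric g=0 .
\end{equation}
For negative Yamabe constant there are solutions with two boundary components, the Euclidean wormholes of \cite{MM}; see also \cite{MS}. On a torus or a K3 surface, every conformal class which contains no Ricci-flat metric has negative Yamabe constant. So on these manifolds the theorems above apply only to a finite-dimensional family of classes. One might expect a little negative curvature to open the cusp \eqref{cusp} into a long thin throat leading to a second boundary. In this paper we show that this does not happen.

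Throughout, $N$ is a closed connected manifold of dimension $n\geq3$. An \emph{Einstein manifold} is a complete connected $(n+1)$-manifold $(X,g_+)$, without boundary, with $\Ric g_+=-ng_+$. A conformally compact end is called a \emph{Poincar\'e end}. We call $X$ \emph{Poincar\'e--Einstein} if it is the union of a compact set and finitely many Poincar\'e ends. An end is a \emph{cusp} if on it $g_+=\phi^2d\tau^2+e^{-2\tau}h_\tau$, where as $\tau\to\infty$ one has $\phi\to1$ and $h_\tau$ converges to a Ricci-flat metric on $N$.

Our extension of the Witten--Yau theorem is:
\begin{theorem}\label{connected}
Let $g$ be a metric on $N$, assumed integrable if it is Ricci-flat. There is $\ep>0$ with the following property. Let $\ga$ be a smooth metric on $N$ with
\begin{equation}\label{near}
|\ga-g|_g<\ep,\qquad R_\ga>-\ep ,
\end{equation}
and let $X$ be an Einstein manifold having a Poincar\'e end with conformal infinity $(N,[\ga])$. Then $\pi_1(N)\to\pi_1(X)$ is onto, and one of the following holds:
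\begin{itemize}
\item $X$ is Poincar\'e--Einstein with connected boundary $N$;
\item $g$ is Ricci-flat, and $X$ has exactly one other end, which is a cusp.
\end{itemize}
\end{theorem}
\noindent
Here a Ricci-flat metric $g$ is \emph{integrable} if the nearby Ricci-flat metrics $g'$ with $\dv_g g'=0$ form a manifold whose tangent space at $g$ is $\R g\oplus\ker L$. The operator $L=\nabla^*\nabla-2\mathring R$ acts on transverse traceless tensors. Integrability holds whenever the universal cover has a parallel spinor (\cite{AKWW}). So it holds for flat manifolds, K3 surfaces, and manifolds of holonomy $SU(m)$, $Sp(m)$, $G_2$ or $Spin(7)$. No sign is assumed for $L$.

Thus no wormhole has a boundary component $C^2$-close to a flat or Calabi--Yau conformal class. The main ingredient is a local statement, which does not mention conformal infinity.
\begin{theorem}\label{stability}
Let $(N,g)$ be Ricci-flat and integrable. Suppose that an Einstein manifold $X$ contains a domain $N\times(-1,1)$ on which $g_+$ is sufficiently close to $g_c$ in the $C^\infty$ topology, and that $N\times\{0\}$ separates $X$. Let $Y$ be the closed side into which $t$ increases. Then either $Y$ is compact, or $Y$ is the union of a compact set and a single cusp.
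\end{theorem}
\noindent
The exact case of Theorem~\ref{stability} follows from Kasue's splitting theorem \cite{K}, which needs only $\Ric\geq-n$. The approximate case is false under that hypothesis. For flat $h$, the two-ended metrics $dt^2+\cosh^2t\,h$ have $\Ric\geq-n$ and contain domains arbitrarily close to $g_c$. So the full Einstein equation has to be used.

Theorem~\ref{stability} also restricts closed Einstein manifolds. If $N$ is flat and a closed Einstein manifold contains such a domain, separating or not, then $N$ is not $\pi_1$-injective. Hence in no dimension can the metrics obtained by gluing finite volume hyperbolic manifolds along their cusps be perturbed to Einstein metrics.

The proof of Theorem~\ref{connected} is unaffected by what happens inside a small ball of $N$. This gives an obstruction to existence.
\begin{theorem}\label{nofill}
Let $(N,g)$ be as in Theorem~\ref{connected} and let $z_0\in N$. There is $\ep>0$ with the following property. If $\ga$ satisfies \eqref{near} and $(N\setminus\overline{B_\ep(z_0)},\ga)$ embeds conformally in the conformal infinity of a Poincar\'e--Einstein manifold, then $N$ bounds a compact manifold, which is orientable if $N$ is.
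\end{theorem}
\noindent
Take $N$ to be a K3 surface, which has signature $-16$. The simply connected spin manifold $K3\#\overline{K3}$ bounds, but by Theorem~\ref{nofill} it carries a nonempty open set of conformal classes with no Poincar\'e--Einstein filling of any topology. The non-existence theorems of Gursky--Han \cite{GuH} and Gursky--Han--Stolz \cite{GHS} concern positive classes and a fixed spin filling. The rigidity theorem of Hijazi--Montiel \cite{HM} requires a spin filling and an exact twistor spinor.

We do not know whether integrability can be dropped. The constants $\ep$ come from compactness arguments and are not effective. Our results do not decide which conformal classes on a sphere have fillings.

In \S\ref{visual} we show that $X$ has a collar of definite size. We use the boundary values of distance functions, as introduced by Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. Their combination with the sharp Sobolev inequality is the method of the Liouville theorems of Chang--Ge \cite{ChG} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ} for $n=3$; see also \cite{Lo}. In \S\ref{throat} we prove Theorem~\ref{stability}. The new step is Lemma~\ref{key}. In \S\ref{final} we prove Theorems~\ref{connected} and~\ref{nofill}, using the Busemann function argument of \cite{CG}.

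\section{The Visual Functions}\label{visual}

In this section we attach to each point of $X$ a function on the conformal infinity, and we use these functions as coordinates near infinity. We write $\Delta=\nabla^i\nabla_i$, $2^*=2n/(n-2)$ and $m=2^{-n}\Vol(S^n)$.

We use two results on Ricci curvature repeatedly. The first is the splitting theorem of Cheeger--Colding \cite{CC}: a pointed Gromov--Hausdorff limit of complete manifolds with $\Ric\geq-o(1)$ which contains a line splits as $\R\times Z$. The second is the regularity theorem of Anderson \cite{An} and Colding \cite{Co}. Suppose that a small ball of radius $r$ in an Einstein manifold is close enough to the Euclidean ball of the same dimension, either in volume or in the Gromov--Hausdorff sense. Then the concentric ball of radius $cr$ has bounded geometry at scale $r$, with $c=c(n)$. In particular, Gromov--Hausdorff convergence of Einstein manifolds to a smooth manifold of the same dimension is smooth.

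Let $X$ have a Poincar\'e end with conformal infinity $M$. We assume the usual polyhomogeneous boundary regularity (\cite{CDLS}). Then each smooth representative $\ga$ determines a collar in which
\[
g_+=x^{-2}(dx^2+\ga_x),\qquad \ga_x=\ga-x^2P+o(x^2),
\]
where $P$ is the Schouten tensor of $\ga$, and the expansion may be differentiated. The level sets of $x$ have outward mean curvature
\begin{equation}\label{meancurv}
n+\frac{R_\ga}{2(n-1)}\,x^2+o(x^2).
\end{equation}
For $p\in X$ and $z\in M$ set
\[
\be_p(z)=\lim_{x\to0}\big(d(p,(z,x))+\log x\big),\qquad w_p=e^{-(n-2)\be_p/2}.
\]

\begin{lemma}\label{basic}
The limit is uniform in $z$, and $|\be_p-\be_q|\leq d(p,q)$. For each $z$ there is a ray from $p$ along which $\be_\cdot(z)$ decreases at unit rate. Moreover:
\begin{enumerate}
\item $w_p$ is a weak subsolution:
\[
-\Delta w_p+\tfrac{n-2}{4(n-1)}R_\ga w_p\leq n(n-2)w_p^{2^*-1}.
\]
\item $\int_Mw_p^{2^*}\leq m\,\theta(p)$, where $\theta(p)\leq1$ is the limit as $r\to\infty$ of the ratio of $\Vol B_r(p)$ to the volume of the hyperbolic ball.
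\item If $R_\ga\geq-\eta$ on a compact domain $K\subset M$, with $\eta>0$, then $t_K(p)=\min_K\be_p$ satisfies $\Delta t_K\leq-n+\eta e^{2t_K}$ weakly on the open set where the minimum is not attained on $\partial K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $f_x(z)=d(p,(z,x))+\log x$. The triangle inequality gives $f_x\leq f_{x'}$ for $x<x'$. Choose a thin collar not containing $p$. Along a unit speed geodesic in it, $v=(-\log x)'$ satisfies $v'\geq(1-v^2)/2$. A minimizing geodesic from $p$ to $(z,x)$ enters the collar for the last time with $v\geq0$, so after a further length $\ell$ one has $1-v\leq e^{-\ell/2}$. Integrating the horizontal velocity shows that the geodesic passes height $x'$ within distance $Cx'^{1/4}$ of $(z,x')$. Hence $f_x\geq f_{x'}-Cx'^{1/4}$, and the convergence is uniform. The ray is a limit of these geodesics.

For (1), let a smooth positive function $\psi$ touch $w_p$ strictly from above at $z$. Let $\hat x$ be the defining function of $\hat\ga=\psi^{4/(n-2)}\ga$. The corresponding function $\hat\be_p$ has a strict local minimum $0$ at $z$. So on $\{\hat x=\ep\}$ the distance from $p$ has a local minimum $d=-\log\ep+o(1)$, at a point tending to $z$. By Laplacian comparison, the mean curvature there is at most $n\coth d=n+2n\ep^2+o(\ep^2)$. Now \eqref{meancurv} gives $R_{\hat\ga}(z)\leq4n(n-1)$, which is (1) in the viscosity sense. For a continuous function this implies the inequality in the sense of distributions, and then $w_p\in H^1$.

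The part of $B_r(p)$ in the collar has volume $(1+o(1))n^{-1}e^{nr}\int_Me^{-n\be_p}$. The hyperbolic ball has volume $(1+o(1))n^{-1}e^{nr}m$. This gives (2), by Bishop--Gromov.

Finally, $t_K$ is the locally uniform limit of $\log\ep+\rho$, where $\rho$ is the distance to $K\times\{\ep\}$. Write $\Delta\rho=-n+y$ along a minimizing normal geodesic. The Riccati inequality gives $dy/d\rho\leq2y$, and initially $y\leq\eta\ep^2$ by \eqref{meancurv}. So $\Delta\rho\leq-n+\eta\ep^2e^{2\rho}$ in the barrier sense, and (3) follows.
\end{proof}

We recall three standard facts about nonnegative subsolutions as in (1), with $R\geq-1$, for uniformly elliptic metrics on a ball $B_r$ (see \cite[Chapter 8]{GT}). Testing with $\chi^2w$ bounds $w$ in $H^1_{loc}$ in terms of its $L^{2^*}$ norm. If that norm is small, Moser iteration gives
\begin{equation}\label{moser}
\sup_{B_{r/2}}w\leq Cr^{-(n-2)/2}\|w\|_{L^{2^*}(B_r)}.
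\end{equation}
If uniformly bounded subsolutions $w_j$ converge to $w$ in $L^1$ and $\zeta_j\to\zeta$, then the local maximum principle applied to $(w_j-c)_+$ gives
\begin{equation}\label{hartogs}
\limsup_j w_j(\zeta_j)\leq\lim_{\rho\to0}\ \esssup_{B_\rho(\zeta)}w .
\end{equation}

Now fix $(N,g)$ and $z_0$. Call $X$ \emph{$\ep$-adapted} if it has a Poincar\'e end whose conformal infinity, with a suitable representative, contains $(U,\ga)$ isometrically. Here $\ga$ satisfies \eqref{near}, and $U$ is either $N$ or $N\setminus\overline{B_\ep(z_0)}$. After doubling $\ep$, this covers the hypotheses of Theorems~\ref{connected} and~\ref{nofill}.

Give $N\times\R_+$ the model metric $g_V=x^{-2}(dx^2+g)$. For $y=(z,x)$ set
\[
W_y(\zeta)=\Big(\frac{x}{x^2+d_g(z,\zeta)^2}\Big)^{(n-2)/2},\qquad
e(y)=\ep+x+\frac{\ep}{\max(x,d_g(z,z_0))}.
\]
When $U=N$, the last term of $e$ is omitted. In Euclidean space, the $W_y$ are the visual functions of $\Hy^{n+1}$. They are exactly the positive extremals of the Sobolev inequality with $\int W^{2^*}=m$. In the rest of this section, $\|\cdot\|$ is the norm of $L^{2^*}(U)$.

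\begin{lemma}\label{blowup}
Let $X_j$ be $\ep_j$-adapted. Suppose that $e(y_j)\to0$ and $\|w_{p_j}-W_{y_j}\|\leq\frac12m^{1/2^*}$. Then a subsequence of $(X_j,p_j)$ converges smoothly to $\Hy^{n+1}$. The limit can be identified isometrically with that of $(N\times\R_+,g_V,y_j)$ so that $\|w_{q_j}-W_{y_j'}\|\to0$ whenever $q_j$ and $y'_j$ tend to the same point.
\end{lemma}
\begin{proof}
Dilate $N$ about $z_j$ by $x_j^{-1}$, and multiply the functions by $x_j^{(n-2)/2}$. The metrics converge uniformly on compact sets to the Euclidean metric. The deleted ball either goes to infinity or shrinks to a point. Away from that point, a subsequence of $w_{p_j}$ converges weakly in $H^1_{loc}$ to a function $w$ with
\[
-\Delta w\leq n(n-2)w^{2^*-1},\qquad \int w^{2^*}\leq m\liminf\theta(p_j).
\]
The hypothesis and lower semicontinuity of the norm give $w\neq0$.

Test the inequality with $\chi^2w$, where $\chi\to1$ are cutoffs vanishing near the deleted point and near infinity, with $\int|\nabla\chi|^n\to0$. One obtains $\int|\nabla w|^2\leq n(n-2)\int w^{2^*}$. The sharp Sobolev constant is $n(n-2)m^{2/n}$, so $\int w^{2^*}\geq m$. Therefore equality holds throughout. It follows that $w$ is an extremal $W_y$, that the convergence is strong in $L^{2^*}$, and that $\theta(p_j)\to1$. By Bishop--Gromov, every ball about $p_j$ has asymptotically the hyperbolic volume. So $(X_j,p_j)$ converges smoothly to $(\Hy^{n+1},p)$.

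If $q_j\to q$, then $w_{q_j}$ is comparable with $w_{p_j}$, and the same argument applies to it. After a diagonal argument, $w_{q_j}\to W_{f(q)}$ for a map $f:\Hy^{n+1}\to\Hy^{n+1}$. The distance between two points of $\Hy^{n+1}$ is the supremum of the difference of their functions $\be$. So $f$ is $1$-Lipschitz.

Let $\zeta\in\R^n$ not be the deleted point, and choose $\zeta_j\to\zeta$ with $w_{p_j}(\zeta_j)\to W_{f(p)}(\zeta)$. Let $q_j$ be the point at distance $\ell$ on the ray from $p_j$ associated to $\zeta_j$, and let $q_j\to q$. By \eqref{moser} and \eqref{hartogs},
\[
W_{f(q)}(\zeta)\geq e^{(n-2)\ell/2}W_{f(p)}(\zeta).
\]
Since $d(f(p),f(q))\leq\ell$, this forces $f(q)$ to be the point at distance $\ell$ on the ray from $f(p)$ to $\zeta$. Hence $f$ maps each closed ball about $p$ onto the closed ball of the same radius about $f(p)$. A $1$-Lipschitz surjection between isometric compact metric spaces is an isometry.
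\end{proof}

\begin{theorem}\label{collar}
Let $x_0$ be small, and let $\ep$ be small depending on $x_0$. Set
\[
V=\{(z,x):\ x<x_0,\ \max(x,d_g(z,z_0))>\ep/x_0\},
\]
or $V=N\times(0,x_0)$ if $U=N$. For every $\ep$-adapted $X$ there is an embedding $F:V\to X$ with the following properties.
\begin{enumerate}
\item Each derivative of $F^*g_+$ is bounded with respect to $g_V$, independently of $X$.
\item $|F^*g_+-g_V|(y)$ and $\|w_{F(y)}-W_y\|$ tend to zero with $e(y)$, uniformly in $X$.
\item If $U=N$, then $F(V)$ contains a neighborhood of the Poincar\'e end.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Omega'$ be the set of $p\in X$ with $\|w_p-W_y\|\leq\frac12m^{1/2^*}$ for some $y\in V$. Arguing by contradiction, Lemma~\ref{blowup} gives the following. For each $p\in\Omega'$ there is a smooth almost isometry $\varphi_p$ of $B_{100}(p)$ into $N\times\R_+$ such that $\|w_q-W_{\varphi_p(q)}\|$ is small for all $q$. The errors tend to zero with $e(y)$.

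The function $W_y$ determines $y$ up to a small error. So the maps $\varphi_p$ are $C^0$-close on overlaps, and, being almost isometries, they are close with derivatives. Choose a net in $\Omega'$ and a subordinate partition of unity, and take the center of mass of the $\varphi_p$. This gives a smooth map $\Phi$ on the $10$-neighborhood of $\Omega'$ with the same estimates. We have $\Phi^{-1}(V)\subset\Omega'$. For $p\in\Omega'$, the map $\Phi$ takes $B_5(p)$ diffeomorphically onto a set containing $B_4(\Phi(p))$. Therefore $\Phi:\Phi^{-1}(V)\to V$ is a covering.

Now fix $X$ and consider a point $p=(z,x)$ of its own collar, where $x$ is very small and $z\in N'=N\setminus B_{2\ep/x_0}(z_0)$. (Take $N'=N$ if $U=N$.) Paths in the collar show that $w_p$ is bounded below by nearly $W_{(z,x)}$ on a large multiple of $B_x(z)$. By Lemma~\ref{basic}(2), $\|w_p-W_{(z,x)}\|$ is then small. So $\Phi(p)$ is close to $(z,x)$, and the inclusion $N'\times\{x\}\to V$ lifts to the covering. This inclusion is onto on $\pi_1$. Hence the component of $\Phi^{-1}(V)$ which contains these points is mapped diffeomorphically onto $V$. Let $F$ be the inverse.
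\end{proof}

\section{Proof of Theorem~\ref{stability}}\label{throat}

Let $X_i$ be a sequence of Einstein manifolds as in the theorem, whose metrics on $N\times(-1,1)$ converge to $g_c$, and with $Y_i$ noncompact. It suffices to show that, along a subsequence, $Y_i$ is the union of a compact set and a cusp. We pass to subsequences without comment. The first step is that the convergence propagates inward.

\begin{lemma}\label{propagate}
For every $T$, a neighborhood of $\partial Y_i$ converges smoothly to $(N\times(-1,T),g_c)$.
\end{lemma}
\begin{proof}
Choose $q_j\to\infty$ in $Y_i$ and set $b_i=\lim_j\big(d(\cdot,q_j)-d(\partial Y_i,q_j)\big)$. This function is $1$-Lipschitz and satisfies $\Delta b_i\leq n$. From each point there is a ray along which it decreases at unit rate. Its minimum on $\partial Y_i$ is $0$, and a path from outside $Y_i$ to $q_j$ must cross $\partial Y_i$. So the limit $b$ satisfies $b+t\geq0$ on $N\times(-1,1)$, with equality somewhere on $\{t=0\}$. Since $\Delta t=-n$, the strong maximum principle gives $b=-t$.

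Suppose that the convergence, together with $b_i\to-t$, holds on $N\times(-1,T)$. We extend it past $T$. Let $p_i$ correspond to a point $(z,T-r^2)$, and dilate by $r^{-1}$. Consider any limit obtained by letting $i\to\infty$ and then $r\to0$. It contains a flat open half-space, on which the rescaled function $b$ is the height. It also contains a line on which $b$ is an arclength parameter, formed by a vertical ray of the half-space and a limit of rays of $b_i$. By the splitting theorem the limit is $\R\times Z$, and the first coordinate is $b$. The half-space is open and closed in the connected set $\{b>0\}$, so $Z=\R^n$.

By the regularity theorem, for some small $r$ and all large $i$ the balls $B_{cr}(p_i)$ have bounded geometry, uniformly in $z$. We may assume $cr>10r^2$. So the smooth limit extends a definite distance past $T$. In it, the vertical geodesics continue with $b$ decreasing at unit rate. They therefore remain disjoint and free of focal points. Einstein metrics are real analytic, so in the resulting normal coordinates the metric is still $g_c$.
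\end{proof}

Translating $t$, we may assume from now on that $\Vol(N,g)=1$. Far inside, we shall foliate $Y_i$ by hypersurfaces $\Sigma_\tau\cong N$ of constant mean curvature, with $\tau$ increasing inward. Write
\[
g_+=\phi^2d\tau^2+\ga_\tau,\qquad \av\phi=1,
\]
where $\av$ is the average over a leaf. Let $A=a+\frac Hn I$ be the shape operator for the outward normal, with $a$ trace-free. Set
\[
s=\Vol(\Sigma_\tau)^{1/n},\qquad h_\tau=s^{-2}\ga_\tau,\qquad y=n-H,\qquad \mu=n-H^2/n .
\]
Then $\ga'=-2\phi A$ and $s'/s=-H/n$. The Gauss, Codazzi and Riccati equations for an Einstein metric become
\begin{gather}
R_\ga=-(n-1)\mu-|a|^2,\qquad \dv a=0,\label{constraint}\\
a'=\tf\nabla^2\phi-\phi\tf\Ric_\ga+\phi Ha,\label{evolution}\\
H'=\Delta\phi+(|a|^2-\mu)\phi .\label{ray}
\end{gather}
Averaging \eqref{ray} over a leaf, and subtracting the result from \eqref{ray}, gives
\begin{gather}
y'=\mu-\av(\phi|a|^2)\leq2y,\label{yode}\\
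\Delta\phi-\mu(\phi-1)=\av(\phi|a|^2)-\phi|a|^2 .\label{lapse}
\end{gather}

The inner side of each leaf is noncompact, so it contains a ray which realizes the distance from the leaf. If $H>n$, the Riccati inequality would produce a focal point on this ray. Thus $y\geq0$. As long as also $y\leq2$, we have $\mu\geq y\geq0$. Then \eqref{constraint} gives $R_\ga\leq0$, and
\begin{equation}\label{energy}
\cE(\tau):=-\int_NR_{h_\tau}\,dv_{h_\tau}=s^2\big((n-1)\mu+\av|a|^2\big)
\end{equation}
controls both $\mu$ and $a$.

The leaves will be very small, and we look at them on their own scale. Near a leaf $\tau_*$ of size $s_*$, we use the metric $s_*^{-2}g_+$ and the variable $\si=(\tau-\tau_*)/s_*$. Equations \eqref{constraint}--\eqref{ray} and \eqref{lapse} keep their form, with $a$, $H$, $\mu$ multiplied by $s_*$, $s_*$, $s_*^2$. Fix $k\geq10$.

\begin{lemma}\label{key}
There are $\Lambda\geq1$ and $\ep_1>0$ with the following property. Suppose that the foliation is defined for $|\si|\leq\Lambda$, that $\mu\geq0$ there, and that $s_*^{-2}g_+$ is within $\ep_1$ of $d\si^2+g$ in $C^k$. Then
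\[
\cE(\tau_*)\leq\tfrac12\max_{|\si|\leq\Lambda}\cE .
\]
\end{lemma}
\begin{proof}
Let $\lambda_1$ be the least positive eigenvalue of $L$, and choose $\Lambda$ with $\sinh(\sqrt{\lambda_1}\Lambda/2)\geq2$. If no $\ep_1$ works, there is a sequence of examples with $\ep_1\to0$ and
\begin{equation}\label{contra}
\cE(\tau_*)>\tfrac12\delta^2,\qquad\text{where }\delta^2=\max_{|\si|\leq\Lambda}\cE .
\end{equation}
We work in the rescaled metric, and $'$ denotes $\partial_\si$. Norms are taken over a leaf unless otherwise stated. By \eqref{energy}, $\|a\|_{L^2}\leq(1+o(1))\delta$.

We first find the equation satisfied by the limit of $a/\delta$. The right side of \eqref{lapse} is quadratic in $a$. So \eqref{lapse} and its $\si$-derivative give
\[
\|\phi-1\|_{H^2}+\|\phi'\|_{H^2}\leq C\ep_1\big(\|a\|_{L^2}+\|a'\|_{L^2}\big).
\]
By \eqref{evolution}, it follows that
\begin{equation}\label{ricci}
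\|\tf\Ric_\ga+a'\|_{L^2}\leq C\ep_1\big(\|a\|_{L^2}+\|a'\|_{L^2}\big).
\end{equation}
Now differentiate \eqref{evolution}, using
\[
\ga'=-2a-\tfrac{2H}n\ga-2(\phi-1)A .
\]
The first term is transverse traceless. It changes the Ricci tensor by minus the Lichnerowicz Laplacian of $a$. The second is a constant rescaling and does not change the Ricci tensor. The third is controlled by $\|\phi-1\|_{H^2}$. The remaining terms are products of $a$, $a'$, $\phi'$ or $\tf\Ric_\ga$ with small factors, or derivatives of $\phi$ already estimated. With $L=\nabla^*\nabla-2\mathring R$ taken with respect to $g$, we obtain on each leaf
\[
\|a''-La\|_{L^2}\leq C\ep_1\big(\|a\|_{H^2}+\|a'\|_{L^2}\big).
\]
The operator $\partial_\si^2-L$ is elliptic on the cylinder, and the right side can be absorbed in its interior estimate. So $a/\delta$ is bounded in $H^2_{loc}(N\times(-\Lambda,\Lambda))$. A subsequence converges weakly to a family $\alpha(\si)$ of transverse traceless tensors on $(N,g)$ with
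\begin{equation}\label{linear}
\alpha''=L\alpha,\qquad \|\alpha(\si)\|_{L^2}\leq1 .
\end{equation}
By compactness of the trace map, $a(0)/\delta$ and $a'(0)/\delta$ converge in $L^2(N)$.

Next we compute the limit of $\cE(\tau_*)/\delta^2$. Let $h=h_{\tau_*}$. Its scalar curvature has one sign and is $O(\ep_1)$, so $\|R_h\|_{L^2}^2\leq C\ep_1\delta^2$. Together with \eqref{ricci}, this gives
\begin{equation}\label{riclimit}
\Ric_h/\delta\to-\alpha'(0)\qquad\text{in }L^2 .
\end{equation}
By Ebin's slice theorem (\cite[Chapter 12]{Be}) and integrability, after a diffeomorphism tending to the identity we can write $h=g'+\kappa$. Here $g'\to g$ is Ricci-flat, $\kappa\to0$ in $C^2$, $\dv_g\kappa=0$, and $\kappa$ is orthogonal to $\R g\oplus\ker L$.

On such tensors, the linearized Ricci operator at $g$ is $\frac12(L\kappa-\nabla^2\tr\kappa)$, and its trace is $-\Delta\tr\kappa$. So it controls $\tr\kappa$ in $H^2$, and then $\kappa$. Since $\Ric g'=0$, we conclude that $\|\kappa\|_{H^2}\leq C\|\Ric_h\|_{L^2}\leq C\delta$. Let $\kappa_0$ be the limit of $\kappa/\delta$, weakly in $H^2$ and strongly in $H^1$. By \eqref{riclimit}, $\kappa_0$ is transverse traceless and
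\[
\tfrac12L\kappa_0=-\alpha'(0).
\]

The functional $\int R\,dv$ vanishes at $g'$ together with its first variation. Its Taylor remainder after the quadratic term is $O(\|\kappa\|_{C^0}\|\kappa\|_{H^1}^2)$. The second variation formula therefore gives
\begin{equation}\label{second}
\frac{\cE(\tau_*)}{\delta^2}\to\frac14\langle L\kappa_0,\kappa_0\rangle=\sum_{\lambda\neq0}\frac{\|\alpha_\lambda'(0)\|^2}{\lambda},
\end{equation}
where $\alpha_\lambda$ is the component of $\alpha$ in the $\lambda$-eigenspace of $L$. The terms with $\lambda<0$ are nonpositive. For $\lambda>0$, equation \eqref{linear} gives
\[
\frac{\alpha_\lambda'(0)}{\sqrt\lambda}=\frac{\alpha_\lambda(\Lambda/2)-\alpha_\lambda(-\Lambda/2)}{2\sinh(\sqrt\lambda\,\Lambda/2)} .
\]
So the sum in \eqref{second} is at most $\sinh^{-2}(\sqrt{\lambda_1}\Lambda/2)\leq1/4$. This contradicts \eqref{contra}.
\end{proof}

To apply Lemma~\ref{key}, we need small leaves to stay nearly cylindrical. Call a leaf \emph{$\eta$-cylindrical} if the foliation is defined for $|\si|\leq1/\eta$, and $s_*^{-2}g_+$ is within $\eta$ of $d\si^2+h_{\tau_*}$ there, with all derivatives of order at most $1/\eta$. Put $\eta_0=1/10$. All the leaves we consider bound a compact region together with $\partial Y_i$, and lie at distance at least $1$ from $\partial Y_i$.

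\begin{lemma}\label{cylinder}
For every $\eta>0$ there is $s_0>0$, independent of $i$, such that an $\eta_0$-cylindrical leaf with $s\leq s_0$ and $\|h_\tau-g\|_{C^k}\leq\ep_1$ is $\eta$-cylindrical.
\end{lemma}
\begin{proof}
Take a sequence of such leaves with $s\to0$, and rescale by $s^{-2}$. The leaves and their unit neighborhoods converge smoothly. A ray from $\partial Y_i$ to infinity crosses the leaf at rescaled distance at least $1/s$ from its initial point. So the pointed limit contains a line, and it splits as $\R\times Z$.

The limit leaf $\Sigma$ is compact and separates the two ends of the line. Hence $Z$ is compact, and every line $\R\times\{z\}$ meets $\Sigma$. The limit is smooth near $\Sigma$, so by translation it is smooth everywhere, and the convergence is smooth. By the maximum principle, a closed hypersurface of constant mean curvature in $\R\times Z$ is a slice.

The Jacobi operator of a slice is $\Delta$, which is invertible on functions of mean zero. By the implicit function theorem, a metric near the product on a compact piece of $\R\times Z$ has a unique constant mean curvature foliation near the slices. By uniqueness, this extends the given foliation. So the leaves in the sequence are eventually $\eta$-cylindrical.
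\end{proof}

We now complete the proof. Let $\eta$ be small, and let $s_0$ be given by Lemma~\ref{cylinder}; both will be decreased below, independently of $i$. Choose $T\geq2$ with $e^{-T}<s_0$. By Lemma~\ref{propagate} and the implicit function theorem, for large $i$ the region near $T-1\leq t\leq T+3$ is foliated by constant mean curvature hypersurfaces, converging to the level sets of $t$. Let $\tau_0$ label a leaf converging to $\{t=T\}$.

Call $[\tau_0,\tau_1]$ \emph{good} if the foliation is defined there, its leaves are $\eta_0$-cylindrical, and
\begin{equation}\label{good}
y\leq1,\qquad \|h_\tau-g\|_{C^k}\leq\ep_1/2 .
\end{equation}
For large $i$, the interval $[\tau_0,\tau_0+2]$ is good and $\|h_{\tau_0}-g\|_{C^k}<\ep_1/4$. We show that on any good interval with $\tau_1\geq\tau_0+2$ the inequalities \eqref{good} are strict at $\tau_1$.

On such an interval $-1\leq s'/s\leq-2/3$, so $s\leq s_0$, and every leaf is $\eta$-cylindrical. Introduce the variable $\xi=\int_{\tau_0}^\tau d\tau/s$, and let $\xi_1=\xi(\tau_1)$. The foliation extends to $-2\Lambda\leq\xi\leq\xi_1+2\Lambda$. On this interval $\cE\leq C\eta$, and $y\leq2$ by \eqref{yode}. Lemma~\ref{key} gives
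\[
\cE(\xi)\leq\tfrac12\max_{|\xi'-\xi|\leq2\Lambda}\cE(\xi'),\qquad 0\leq\xi\leq\xi_1 .
\]
Iterating this inequality, we obtain
\begin{equation}\label{decay}
\cE(\xi)\leq C\eta\,e^{-c\min(\xi,\,\xi_1-\xi)},
\end{equation}
with $c,C>0$ depending only on $(N,g)$.

First consider the metrics $h_\tau$. We have
\[
\partial_\xi h=-2\phi\,(sa)\,h-\tfrac2n(\phi-1)\,sH\,h .
\]
By \eqref{energy} and \eqref{lapse}, the $L^2$ norms of $sa$ and $\phi-1$ are $O(\cE^{1/2})$. Their derivatives of order up to $2k+n$ are bounded, because the leaves are $\eta$-cylindrical. Interpolation gives $\|\partial_\xi h\|_{C^k}\leq C\cE^\vartheta$ for some $\vartheta>0$. By \eqref{decay}, the total change in $h$ is at most $C\eta^\vartheta$. This is less than $\ep_1/4$ if $\eta$ is small.

Next consider $y$. At $\tau=\tau_1-1$, both $\xi$ and $\xi_1-\xi$ are at least $1/(3s)$. So \eqref{energy} and \eqref{decay} give
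\[
y(\tau_1-1)\leq Cs^{-2}e^{-c/(3s)}<1/10
\]
if $s_0$ is small. Then \eqref{yode} gives $y(\tau_1)\leq e^2/10<1$.

Thus \eqref{good} is strict at $\tau_1$. The leaves just beyond an $\eta$-cylindrical leaf are $\eta_0$-cylindrical. So the set of good $\tau_1$ is open and closed, and $[\tau_0,\infty)$ is good. Letting $\xi_1\to\infty$ in \eqref{decay}, we find that $y$, $a$ and $\phi-1$ decay faster than any exponential in $\tau$. Hence $e^\tau s$ has a positive limit and $h_\tau$ converges. The limit is Ricci-flat, since the leaves become arbitrarily cylindrical. The foliated region is complete and has boundary $\Sigma_{\tau_0}$, so it is the whole inner side of $\Sigma_{\tau_0}$. It is a cusp, and Theorem~\ref{stability} is proved.

To obtain the consequence for closed manifolds stated in \S\ref{intro}, pass to the covering $\hat X$ whose fundamental group is the image of $\pi_1(N)$. There the lift of $N$ separates, since every loop is homotopic into $N$. The injectivity radius of $\hat X$ is bounded below, so $Y$ contains no cusp, and it is compact. If $N$ were flat and $\pi_1$-injective, then $Y$ would retract onto its aspherical boundary. This is impossible.

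\section{Proof of Theorems~\ref{connected} and~\ref{nofill}}\label{final}

Fix a small $x_0$ in Theorem~\ref{collar}, and put $x_1=x_0/100$. For an $\ep$-adapted $X$, let $\Sigma=F(N\times\{x_1\})$. Let $\hat X$ be the covering whose fundamental group is the image of $\pi_1(\Sigma)$. The embedding $F$ lifts to $\hat X$, and $\Sigma$ separates $\hat X$. Let $Y$ be the closed side into which $x$ increases.

\begin{lemma}\label{inner}
For small $\ep$, either $Y$ is compact, or $g$ is Ricci-flat and $Y$ is the union of a compact set and a cusp.
\end{lemma}
\begin{proof}
Take a sequence $X_i$ with $\ep_i\to0$ and $Y_i$ noncompact. We show that the second alternative holds along a subsequence. By Theorem~\ref{collar}, the metrics $F_i^*g_+$ subconverge smoothly to an Einstein metric $g_\infty$ on $N\times(0,x_0)$, and $|g_\infty-g_V|\to0$ as $x\to0$.

The functions $w_{F_i(y)}$ subconverge, weakly in $H^1_{loc}(N\setminus\{z_0\})$, to subsolutions $w_y$. The cutoffs used in Lemma~\ref{blowup} show that $w_y$ is a subsolution on all of $N$. It is close to $W_y$ in $L^{2^*}$. By \eqref{moser} and \eqref{hartogs}, applied on balls of radius comparable with $x$, the function
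\[
t(y)=-\frac2{n-2}\log\esssup_Nw_y
\]
is finite, and $t-\log x$ is small and tends to zero as $x\to0$. By Lemma~\ref{basic}, $t$ is $1$-Lipschitz for the limit of the distance functions of $X_i$, and hence also for that of $\hat X_i$.

We claim that $\Delta t\leq-n$. Let $y$ range over a compact set, on which the $w_y$ are uniformly bounded. To apply Lemma~\ref{basic}(3), we move the maximum away from $z_0$. Given $\eta>0$, choose a smooth $f\geq0$ of mean $\eta$, supported near $z_0$. Let $u$ solve $-\Delta_gu=f-\eta$ with $\min u=1$. Then $\|u-1\|_{L^1}\leq C\eta$. If $f$ is concentrated enough, $u(z_0)$ is as large as we please. So we may arrange that, on some ball $B_{2r}(z_0)$, the quotient $w_y/u$ is less than half its essential supremum over $N$.

Let $u_i$ solve the corresponding equation for $\ga_i$. By the De Giorgi estimate, $u_i\to u$ uniformly. For large $i$, the metric $u_i^{4/(n-2)}\ga_i$ has scalar curvature at least $-C\eta$, and its visual functions are $w_p/u_i$. Let $K=N\setminus B_r(z_0)$. By \eqref{moser} and \eqref{hartogs}, the maximum of $w_{F_i(y)}/u_i$ over $K$ converges to $\esssup w_y/u$. For large $i$ it is attained only in the interior of $K$. So Lemma~\ref{basic}(3) gives, in the limit,
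\[
\Delta t^\eta\leq-n+C\eta,\qquad t^\eta(y)=-\frac2{n-2}\log\esssup\,(w_y/u).
\]
As $\eta\to0$, we have $u\geq1$ and $u\to1$ in measure. Hence $t^\eta\to t$, uniformly by equicontinuity, and the claim follows. The rays to the maximum points converge as well. So from each point with $x<x_0/10$ there is a geodesic along which $t$ decreases at unit rate.

Let $b_i$ be the Busemann function on $\hat X_i$ of a sequence tending to infinity in $Y_i$, as in Lemma~\ref{propagate}. Let $b$ be the limit on $N\times(0,x_0)$. Then $\Delta(t+b)\leq0$. We check that the minimum of $t+b$ on $N\times\{x_1\}$ is its minimum on $N\times(0,x_0/10)$.

From a point with $x<x_1$, follow the rays of $b_i$ until they cross $\Sigma$. Along them $b$ decreases at unit rate, and $t$ increases by no more than their length. From a point with $x>x_1$, follow the geodesic along which $t$ decreases at unit rate until it reaches $x=x_1$. In both cases $t+b$ does not increase. So $t+b$ has an interior minimum, and it is constant on $N\times(0,x_0/10)$.

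It follows that $\Delta t=-n$, so $t$ is smooth, and $|\nabla t|=1$. Bochner's formula gives $|\nabla^2t|^2=n$, and therefore $\nabla^2t=-(g_\infty-dt^2)$. So for small $x$,
\[
g_\infty=dt^2+e^{-2t}h,
\]
where $h$ is a metric on a compact level set of $t$. The Einstein equation says that $h$ is Ricci-flat.

As $x\to0$, we have $g_\infty-g_V\to0$ and $t-\log x\to0$, with bounded higher derivatives. So $dt-d\log x\to0$. The level sets of $t$ are thus graphs over $N$, and their projections to $N$ are $(1+o(1))$-bi-Lipschitz diffeomorphisms from $h$ to $g$. Hence $h$ is isometric to $g$. In particular $g$ is Ricci-flat, and so it is integrable. The manifolds $\hat X_i$ now contain separating domains converging smoothly to a piece of the cusp \eqref{cusp}, with noncompact inner sides. Theorem~\ref{stability} completes the proof.
\end{proof}

In the setting of Theorem~\ref{nofill}, $X$ is Poincar\'e--Einstein. So its injectivity radius, and that of $\hat X$, is bounded below. Hence $Y$ contains no cusp, and it is a compact manifold with boundary $N$. The group $\pi_1(\hat X)$ is generated by loops in the two-sided hypersurface $\Sigma$. So $\hat X$ is orientable if $N$ is. This proves Theorem~\ref{nofill}.

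In the setting of Theorem~\ref{connected}, $U=N$. The set $E=F(N\times(0,x_1])$ is a neighborhood of the Poincar\'e end. It is complete and has boundary $\Sigma$, so its lift is the whole outer side of $\Sigma$ in $\hat X$. Any other component of the preimage of $E$ would lie in $Y$ and have infinite volume. But $Y$ has finite volume by Lemma~\ref{inner}. So the covering has one sheet. Thus $\pi_1(N)\to\pi_1(X)$ is onto and $X=E\cup Y$. The two alternatives of Lemma~\ref{inner} are then those of Theorem~\ref{connected}.

\end{document}
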